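\documentclass[a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Question}[Theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\intr}[1]{\langle|#1|\rangle}
\DeclareMathOperator{\md}{md}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Curvature bounds on saddle discs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every continuous saddle disc in a $\CAT(\kappa)$ space is $\CAT(\kappa)$ in its intrinsic metric. This confirms Shefel's conjecture and covers all length-minimizing discs, with no regularity assumption. An example shows that the intrinsic metric cannot be replaced by the length metric defined by curves in the parameter disc, even for length-continuous, length-minimizing discs.
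\end{abstract}

\maketitle

\section{Introduction}

Lytchak and Wagner \cite{LW}, building on \cite{Pet,PS}, studied how upper curvature bounds pass from a space to its length-minimizing discs. We show that only a convex hull property of such discs matters, and that no regularity is needed.

Let $f:X\to Y$ be a continuous map from a Peano continuum to a $\CAT(\kappa)$ space. There are two ways to pull back lengths. The infimum of the lengths $\ell(f\circ\gamma)$ over curves $\gamma$ from $x$ to $x'$ defines the \emph{length metric space} $\langle X\rangle_f$. The map is \emph{length-continuous} if this pseudodistance is finite and continuous. Alternatively, one first collapses the components of the fibers of $f$ to points, and takes the same infimum over curves in the quotient $|X|_f$. This gives the \emph{intrinsic space} $\intr X_f$ of \cite[Section 2]{PS}. The two spaces agree if the fibers of $f$ are totally disconnected, in particular for embeddings. Distances may be infinite, and we call such a space $\CAT(\kappa)$ if every class of points at finite mutual distance is $\CAT(\kappa)$.

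Set $R_\kappa=\pi/\sqrt\kappa$ for $\kappa>0$ and $R_\kappa=\infty$ otherwise. A \emph{small convex set} is a closed convex subset of a ball of radius $<R_\kappa/2$ in $Y$. A continuous map $f$ from the closed disc $\D$ to $Y$ is \emph{saddle} if, for every small convex set $K$, each component of $\D\setminus f^{-1}(K)$ meets $\mathbb S^1$. In $\R^n$ this says that no hyperplane cuts a cap off the disc; for singular targets compare \cite{Kal}.

\begin{Theorem}\label{thm:main}
Let $f:\D\to Y$ be a saddle map to a $\CAT(\kappa)$ space. Then $\intr\D_f$ is $\CAT(\kappa)$. If $f|_{\mathbb S^1}$ has length less than $2R_\kappa$, then all distances in $\intr\D_f$ are finite and it is homeomorphic to the disc retract $|\D|_f$.
\end{Theorem}

The case $Y=\R^3$ is Shefel's conjecture; see \cite[Chapter 4]{AKP} and, for a recent statement, \cite{Koh}. Shefel proved it for maps to the plane and for graphs of functions \cite{She1,She2}.

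A continuous map $f:\D\to Y$ is \emph{length-minimizing} if no continuous $g$ with the same boundary values satisfies $\ell(g\circ\gamma)\le\ell(f\circ\gamma)$ for all curves $\gamma$, with strict inequality for one of them. A map on $[0,1]^2$ is \emph{ruled} if its restrictions to the vertical segments are geodesics, parametrized in any way.

\begin{Corollary}\label{cor:min}
Let $f$ be a continuous map from a disc to a $\CAT(\kappa)$ space. If $f$ is length-minimizing, harmonic or ruled, then $f$ is saddle. Hence its intrinsic space is $\CAT(\kappa)$.
\end{Corollary}

The main theorem of \cite{LW} asserts that $\langle\D\rangle_f$ is $\CAT(\kappa)$ if $f$ is length-minimizing and length-continuous. Its proof starts by identifying $\langle\D\rangle_f$ with $\intr\D_f$ by means of \cite[Lemma 3.4]{LW}, which is quoted there from \cite[Proposition 9.3]{PS}. Whenever this identification is valid, Corollary \ref{cor:min} contains that theorem. For the intrinsic space, it answers \cite[Question 9.2]{LW} affirmatively and removes the rectifiability assumptions from \cite[Corollaries 1.2, 1.3]{LW}. However, the identification can fail, and with it the literal statement of \cite[Theorem 1.1]{LW}:

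\begin{Theorem}\label{thm:ex}
There is a length-continuous, length-minimizing map $f:\D\to\R^2$ such that $\langle\D\rangle_f$ is not $\CAT(\kappa)$ for any $\kappa$.
\end{Theorem}

Our proof of Theorem \ref{thm:main} does not use that the domain is two-dimensional. It gives the following result, where $\check H^1$ denotes integral \v Cech cohomology.

\begin{Theorem}\label{thm:gen}
Let $f:X\to Y$ be a continuous map from a Peano continuum to a $\CAT(\kappa)$ space. If $\check H^1(f^{-1}(K))=0$ for every small convex set $K$, then $\intr X_f$ is $\CAT(\kappa)$.
\end{Theorem}

We add some remarks on related work and on the proof.

\begin{itemize}
\item Petrunin and Stadler \cite[Theorem 1.1]{PS} treat $\kappa=0$ without regularity assumptions, under a stronger notion of minimality. That theorem is not affected by Theorem \ref{thm:ex}. The saddle condition is much weaker than minimality: Kohlmeier \cite{Koh} found smooth saddle discs in $\R^4$ which are nowhere locally minimizing.

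\item Theorem \ref{thm:gen} applies to every simply connected Peano continuum $X\subset\R^n$ in which each loop contracts within its convex hull. Indeed, a circle-valued map on $X\cap K$ extends to the intersection of $X$ with an open convex neighborhood of $K$, where it lifts to $\R$. This settles the compact, simply connected case of the question on strongly two-convex sets in \cite[Chapter 4]{AKP}. For subsets of two-dimensional spaces, a homological criterion is due to Lytchak and Stadler \cite{LS}.

\item We thicken $X$ to a space $Z$ by attaching a small ball of $Y$ at each point. Curves in $Z$ follow curves in $X$ on a leash, as in the definition of the Fr\'echet distance. An iterated mountain pass construction shows that the distance functions of $Z$ satisfy the $\CAT(\kappa)$ inequality on each ball. Related minimizing properties of geodesics on smooth and polyhedral saddle surfaces were found by Burago and Ivanov \cite{BI1,BI2}.

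\item The remaining task is to extend the inequality to geodesics of $Z$ which bend. Here we use chains of copies of $Y$, the ``puff pastries'' of \cite{AKP}.
\end{itemize}

\section{Preliminaries}

\subsection{Topology}
We call a metrizable space $A$ \emph{acyclic} if $\check H^1(A)=0$, that is, if every continuous map $A\to\R/\mathbb Z$ lifts to $\R$. Connectedness is not required. Let $U,V$ be open subsets of a Peano continuum.
\begin{itemize}
\item[(T1)] If every compact subset of $U$ lies in an acyclic subset of $U$, then $U$ is acyclic.
\item[(T2)] If $U\cup V$ is acyclic, two points which can be joined both in $U$ and in $V$ can be joined in $U\cap V$.
\item[(T3)] If $U\cap V$ is acyclic, then $\check H^1(U\cup V)\to\check H^1(U)$ is onto.
\end{itemize}
The first statement holds because lifting can be tested on loops. The others follow from the Mayer--Vietoris sequence.

We also use \emph{boundary bumping} \cite[Chapter V]{Nad}: if $A$ is a proper subset of a continuum $L$, the closure of each component of $A$ meets the closure of $L\setminus A$. Finally, if compact sets decrease to $S$, their components through a point $x\in S$ decrease to the component of $x$ in $S$.

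\subsection{Metrics induced by maps}\label{sec:ind}
The following facts are in \cite[Section 2]{PS}. The space $|X|_f$ is metrized by the infimum of $\diam f(L)$ over connected sets $L$ containing two given points. It is a Peano continuum, and the projection $X\to|X|_f$ is continuous with connected fibers. The induced map $\bar f:|X|_f\to Y$ is $1$-Lipschitz and preserves lengths of curves. The space $\intr X_f$ is $|X|_f$ with its induced length metric. It is complete, and points at finite distance are joined by geodesics.

Preimages of connected sets under the projection are connected, so $\bar f$ preserves diameters of connected sets. If $K$ is closed and $f^{-1}(K)$ is acyclic, then so is $\bar f^{-1}(K)$, since lifts are constant on the connected fibers. Thus, in Theorem \ref{thm:gen}, we may assume $X=|X|_f$.

\subsection{$\CAT(\kappa)$ spaces}
We refer to \cite{BH,AKP}. Our $\CAT(\kappa)$ spaces are complete and geodesic. In this subsection $Y$ is $\CAT(\kappa)$ with $\kappa\le0$. The distance $|y-y'|$ is convex on $Y\times Y$, and Reshetnyak's quadruple inequality holds, see \cite[Section 2.1]{KS}:
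\begin{equation}\label{eq:quad}
|q-y|^2-|q-y'|^2\le|q'-y|^2-|q'-y'|^2+2|q-q'|\,|y-y'|.
\end{equation}

Differential inequalities are understood in the sense of distributions, along unit speed geodesics. Let $\md$ be the solution of $H''+\kappa H=1$ with $H(0)=H'(0)=0$. A $1$-Lipschitz function $u\ge0$ is \emph{of type $\kappa$} if
\[(\md u)''+\kappa\md u\ge1.\]
A complete geodesic space is $\CAT(\kappa)$ exactly when its distance functions are of type $\kappa$. A \emph{model function} is the distance from a point along a geodesic in the model plane; it gives equality above. If a function of type $\kappa$ on an interval is (strictly) below a model function at two points, it is so in between. Its values at two points and their distance satisfy the triangle inequalities.

\begin{Lemma}\label{lem:type}
\begin{enumerate}
\item If $u$ is of type $\kappa$ on $Y$ and $K\neq\emptyset$ is convex, then $y\mapsto\inf_{w\in K}(u(w)+|w-y|)$ is of type $\kappa$.
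\item Let $v:[0,l]\to Y$ be a unit speed geodesic and $g$ a model function on $[0,l]$. Set $g^*(w)=\max_t(g(t)-|w-v(t)|)$ and $b=\md\max\{g^*,0\}$. Then $b''+\kappa b\le1$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For a model function $\tilde g$ on a segment $[w_0,w_1]\subset Y$ set
\[\tilde u(y)=\min_{w\in[w_0,w_1]}(\tilde g(w)+|w-y|).\]
This is a distance function in the space obtained by gluing a model triangle to $Y$ along the segment. By Reshetnyak's gluing theorem it is of type $\kappa$.

(1) Given $y_0,y_1$, choose almost minimizing $w_0,w_1\in K$ and take $\tilde g(w_i)=u(w_i)$. Our function is at most $\tilde u$, and almost equals it at $y_0,y_1$. This gives the required comparison on $[y_0,y_1]$.

(2) The function $g^*$ is $1$-Lipschitz. If $g^*(w)\le0$, then on each geodesic through $w$ the solution $\md|w-\cdot|$ touches $b$ from above at $w$. So it suffices to consider short segments $[w_0,w_1]$ in $\{g^*>0\}$, and to show $g^*\ge\tilde g$ for the model function with $\tilde g(w_i)=g^*(w_i)$. Let $t_i$ realize $g^*(w_i)$. Then $\tilde u\circ v\le g$ at $t_0,t_1$, hence in between. Consider the pairs $(w,t)$, with $t$ between $t_0$ and $t_1$, for which $\tilde g(w)+|w-v(t)|\le g(t)$. They form a compact set whose section at each $t$ is a non-empty interval. This set is connected and contains both pairs $(w_i,t_i)$, so it projects onto $[w_0,w_1]$.
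\end{proof}

Given non-empty closed convex sets $B_1,\dots,B_n\subset Y$, take copies $Y_0,\dots,Y_n$ of $Y$ and glue $Y_{i-1}$ to $Y_i$ along $B_i$. The resulting \emph{chain} $P$ is $\CAT(0)$. Let $\beta$ be a curve and $\tau_0<\dots<\tau_{n+1}$ a partition of its domain with $\beta(\tau_i)\in B_i$ for $1\le i\le n$. Then $\beta$ lifts to a curve $\hat\beta$ of the same length which runs in $Y_i$ on $[\tau_i,\tau_{i+1}]$. The geodesic between the ends of $\hat\beta$ projects to a polygon $w_0\dots w_{n+1}$, which is shortest among polygons with these ends and with $w_i\in B_i$ for $1\le i\le n$.

\section{Maps with acyclic preimages}\label{sec:acyc}

In Sections \ref{sec:acyc}--\ref{sec:geo} we work under the hypotheses of Theorem \ref{thm:gen} with $\kappa\le0$. We assume that $X=|X|_f$ has more than one point. Replacing $Y$ by a ball and rescaling, we assume $\diam Y\le\frac14$. Note that $X=f^{-1}(Y)$ is acyclic. Fix $o\in Y$ and $\delta\in(0,1)$, and set $Q=|o-\cdot|^2$.

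We will perturb convex functions by the bumps
\[\chi_{y,r}=\max\{0,1-|y-\cdot|^2/r^2\}^2.\]
The function $-\chi_{y,r}$ is a non-decreasing $C^{1,1}$ function of the convex Lipschitz function $|y-\cdot|^2$. Hence $\chi_{y,r}''$ has an upper bound depending only on $r$.

Call $G:X\to\R$ \emph{locally convex} if there is $r>0$ such that on each connected set of diameter at most $r$ we have $G=M\circ f$, for some continuous convex function $M$ on $Y$.

\begin{Lemma}\label{lem:local}
If $G$ is locally convex, then $\{G<0\}$ is acyclic.
\end{Lemma}

\begin{proof}
By (T1), $\{M\circ f<0\}$ is acyclic for every continuous convex $M$. Choose bumps $\chi_j=\chi_{y_j,r/2}$, $1\le j\le n$, whose sum is at least $\frac12$ on $f(X)$. Given $\eps>0$, choose $\mu>0$ such that all functions $Q_j=\eps Q-\mu(\chi_1+\dots+\chi_j)$ are convex. Set
\[U_{s,j}=\{G+Q_j\circ f<s\},\qquad O_j=\{\chi_j\circ f>0\}.\]
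Then $U_{s,j}$ is the union of $U_{s,j-1}$ and $U_{s,j}\cap O_j$, and these intersect in $U_{s,j-1}\cap O_j$. The part of this intersection in any component of $O_j$ is open and closed in a set of the form $\{M\circ f<0\}$. So the intersection is acyclic.

By (T3), $\check H^1(U_{s,n})\to\check H^1(U_{s,0})$ is onto. Since $U_{s,0}\subset U_{s+\mu/2,0}\subset U_{s,n}$, so is $\check H^1(U_{s+\mu/2,0})\to\check H^1(U_{s,0})$. For large $s$ we have $U_{s,0}=X$. Therefore $U_{0,0}$ is acyclic. Now let $\eps\to0$ and apply (T1).
\end{proof}

\begin{Lemma}\label{lem:strand}
Let $M:Y\to\R$ be $1$-Lipschitz with $M''\ge2\delta$, and let $S=\{M\circ f\le0\}$.
\begin{enumerate}
\item For $r>0$ there is $\eps=\eps(r,\delta)>0$ with the following property. If $|f(x)-f(x')|\ge r$, and $N\ni x$, $N'\ni x'$ are continua of diameter at most $\eps$, then at most one component of $S$ meets both $N$ and $N'$.
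\item For $r>0$, only finitely many components of $S$ have diameter at least $r$.
\item Every component of $S$ is a Peano continuum.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Let $\chi,\chi'$ be the bumps of radius $r/3$ at $f(x),f(x')$. Choose $\mu=\mu(r,\delta)$ such that $\tilde M=M-\mu\chi-\mu\chi'$ is convex. Then $\tilde S=\{\tilde M\circ f\le0\}$ is acyclic. Suppose that two components $L_0,L_1$ of $S$ meet both continua. If $\eps$ is small, then $N\cup N'\subset\tilde S$.

Split $S$ into disjoint closed sets $S_0\supset L_0$ and $S_1\supset L_1$. Let $g:X\to[0,1]$ be continuous, with $g=0$ where $\chi\circ f>0$ and $g=1$ where $\chi'\circ f>0$. The map $\tilde S\to\R/\mathbb Z$ given by $g$ on $S_0$ and by $0$ elsewhere is continuous. A lift is constant on the connected set $N\cup L_1\cup N'$. On $L_0$ it differs from $g$ by a constant, so its values on $N$ and $N'$ differ by $1$. This is a contradiction.

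(2) Otherwise, we find distinct components containing pairs $x_n,x_n'$ with $|f(x_n)-f(x_n')|\ge r$, and we may assume $x_n\to x$, $x_n'\to x'$. Small closed connected neighborhoods of $x,x'$ contradict (1).

(3) Let $C$ be a component, $x\in C$ and $0<2r<\diam C$. Apply (2) to $\max\{M,|f(x)-\cdot|^2-r^2\}$. It follows that $\{x'\in C:|f(x')-f(x)|\le r\}$ has finitely many components of diameter at least $r/2$. By boundary bumping, they cover the $r/2$-neighborhood of $x$ in $C$. The one containing $x$ is thus a connected neighborhood of $x$ in $C$, of diameter at most $2r$.
\end{proof}

\section{Thickenings}

\subsection{Definition and first properties}
For $(x,y)\in X\times Y$ set
\[\lambda(x,y)=|f(x)-y|^2+\delta Q(f(x)).\]
This function is $1$-Lipschitz in each variable and jointly convex in $f(x)$ and $y$. Lemma \ref{lem:strand} applies to the sublevel sets of $\lambda(\cdot,y)$. For $h>\delta$, the set $\{\lambda(x,\cdot)<h\}$ is a ball around $f(x)$.

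An \emph{$h$-curve} is a curve $(\alpha,\beta):[0,1]\to\{\lambda<h\}$. For $h>\delta$ define
\[d_h((x,y),(x',y'))=\inf\big(|y-\beta(0)|+\ell(\beta)+|\beta(1)-y'|\big),\]
where the infimum is over all $h$-curves with $\alpha(0)=x$, $\alpha(1)=x'$. This function is symmetric and satisfies the triangle inequality. It is non-increasing in $h$, $1$-Lipschitz in $y$, and at least $|y-y'|$. An $h$-curve can be continued by moving $\beta$ straight inside a ball and then moving $\alpha$ alone. Hence, for $z\in X\times Y$,
\begin{equation}\label{eq:const}
x\mapsto d_h(z,(x,y))\text{ is locally constant on }\{\lambda(\cdot,y)<h\}.
\end{equation}
If we move $\beta(1)$ the fraction $t$ of the way to $f(\alpha(1))$, then $\alpha$ can be continued along any curve of diameter less than $t(h-\delta)$. Therefore $d_h$ is finite, uniformly continuous and bounded.

\begin{Lemma}\label{lem:sheets}
Let $h:[0,1]\to(\delta,\infty)$ be affine. Let $\Gamma(x,w,t)$ be a bounded function on $X\times Y\times[0,1]$, convex in $(w,t)$ and uniformly Lipschitz in $w$. Assume that $\Gamma(\cdot,w,t)$ is locally constant on $\{\lambda(\cdot,w)<h(t)\}$. Then the open set
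\[\{x:\ \lambda(x,w)<h(t)\text{ and }\Gamma(x,w,t)<0\text{ for some }w,t\}\]
is acyclic.
\end{Lemma}

\begin{proof}
For small $\eta>0$ set $G_\eta(x)=\inf\{\Gamma(x,w,t):\lambda(x,w)<h(t)-\eta\}$. On a connected set of diameter at most $\eta$ containing $x_0$, we may replace $\Gamma(x,w,t)$ by $\Gamma(x_0,w,t)$ in this formula. The result is a continuous convex function of $f(x)$. So $G_\eta$ is locally convex. Our set is the increasing union of the sets $\{G_\eta<0\}$, and Lemma \ref{lem:local} and (T1) apply.
\end{proof}

\subsection{Convexity of the distance}
The following proposition is the central step of the proof.

\begin{Proposition}\label{prop:convex}
For $z\in X\times Y$ and $x\in X$, the function $u(x,y,h)=d_h(z,(x,y))$ is convex in $(y,h)\in Y\times(\delta,\infty)$ and of type $\kappa$ in $y$.
\end{Proposition}

\begin{proof}
Write $z=(x_z,y_z)$. Set $\phi_0(x,y,h)=|y_z-y|$ and, recursively,
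\begin{align*}
\psi_k(x,y,h)&=\inf\{\phi_k(x,w,h)+|w-y|:\ \lambda(x,w)<h\},\\
\phi_{k+1}(x,y,h)&=\inf\{a:\ x_z\text{ and }x\text{ can be joined in }\{\psi_k(\cdot,y,h)<a\}\}.
\end{align*}
These functions are $1$-Lipschitz in $y$, so $\phi_k\le\psi_k\le\phi_{k+1}$. We prove by induction:
\begin{itemize}
\item[(a)] $\phi_k(\cdot,y,h)$ is locally constant on $\{\lambda(\cdot,y)<h\}$;
\item[(b)] $\min\{u(x,y,h+\eta),k\eta\}\le\phi_k(x,y,h)\le u(x,y,h)$ for all $\eta>0$;
\item[(c)] $\phi_k$ is convex in $(y,h)$;
\item[(d)] $\phi_k$ is of type $\kappa$ in $y$.
\end{itemize}
This is clear for $k=0$. Assume it for $k$. By (a), the sets $\{\psi_k(\cdot,y,h)<a\}$ are open. Since $\psi_k=\phi_k$ on $\{\lambda<h\}$, statement (a) passes to $k+1$.

\emph{Proof of} (b). Along an $h$-curve with $\alpha$ running from $x_z$ to $x$ we have
\[\psi_k(\alpha(\tau),y,h)\le u(\alpha(\tau),\beta(\tau),h)+|\beta(\tau)-y|\le|y_z-\beta(0)|+\ell(\beta)+|\beta(1)-y|.\]
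This gives the upper bound.

For the lower bound, suppose $\phi_{k+1}(x,y,h)<a\le(k+1)\eta$. Let $O$ be the component of $\{\psi_k(\cdot,y,h)<a\}$ containing $x_z$ and $x$. Its subset $A$ where $u(\cdot,y,h+\eta)<a$ is open. It contains $x_z$, because $\phi_k\ge\phi_0$. For $x'\in O\setminus A$ choose $w$ with $\lambda(x',w)<h$ and $\phi_k(x',w,h)+|w-y|<a$. If $|w-y|\ge\eta$, then $\phi_k(x',w,h)<k\eta$, and the inductive assumption gives $x'\in A$. Hence $|w-y|<\eta$ and $\lambda(x',y)<h+\eta$. By \eqref{eq:const}, $O\setminus A$ is open. So $x\in A$, as required.

\emph{Proof of} (c). Let $(v(t),h(t))$, $t\in[0,1]$, be a constant speed geodesic. Let $g$ be an affine function with $\phi_{k+1}(x,v(t),h(t))<g(t)$ for $t=0,1$. For an interval $J\subset[0,1]$ consider the open set
\[U_J=\{x':\ \psi_k(x',v(t),h(t))<g(t)\text{ for some }t\in J\}.\]
The function $\psi_k$ is convex in $(y,h)$, so $U_{[0,t]}\cap U_{[t,1]}=U_{\{t\}}$. The union $U_{[0,1]}$ of these two sets is acyclic by Lemma \ref{lem:sheets}, applied to
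\[\Gamma=\phi_k(x',w,h(t))+|w-v(t)|-g(t).\]
The points $x_z,x$ can be joined in $U_{\{0\}}$ and in $U_{\{1\}}$. By (T2) they can be joined in $U_{\{t\}}$. Thus $\phi_{k+1}(x,v(t),h(t))\le g(t)$.

\emph{Proof of} (d). We repeat this argument with constant $h$, a unit speed geodesic $v$ on $[0,l]$, and a model function $g$. Since $\phi_{k+1}\ge\phi_0$, we can choose $g$ to exceed $\phi_{k+1}$ at both ends by any prescribed positive amount. The identity $U_{[0,t]}\cap U_{[t,l]}=U_{\{t\}}$ now follows from Lemma \ref{lem:type}(1).

In the notation of Lemma \ref{lem:type}(2), $U_{[0,l]}$ consists of all $x'$ such that $\md\phi_k(x',w,h)<b(w)$ for some $w$ with $\lambda(x',w)<h$. For $\eps>0$, the function
\[H_\eps=\md\phi_k(x',w,h)-b(w)+\eps\,(1-\kappa\md|o-w|)\]
satisfies $H_\eps''+\kappa H_\eps\ge0$ in $w$. As $\kappa\le0$, the function $\Gamma=\max\{H_\eps,0\}-\eps$ is convex in $w$. The corresponding sets in Lemma \ref{lem:sheets} increase to $U_{[0,l]}$ as $\eps\to0$. So $U_{[0,l]}$ is acyclic, and (d) follows.

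The limit $\phi=\lim\phi_k$ satisfies (c) and (d). In particular, it is continuous in $h$. By (b), $\phi(x,y,h)\le u(x,y,h)\le\phi(x,y,h-\eta)$ for all small $\eta>0$. Hence $u=\phi$.
\end{proof}

\subsection{The space $Z$}
From now on $h=2\delta$ and $d=d_h$. Convexity in the parameter and boundedness of $d_{3\delta/2}$ give a constant $\Lambda$ with
\begin{equation}\label{eq:lip}
0\le d-d_{h+\eta}\le\Lambda\eta\qquad\text{for all }\eta\ge0.
\end{equation}
Set $E=\{\lambda\le h\}$. Its section $K_x=\{\lambda(x,\cdot)\le h\}$ is a closed ball around $f(x)$, of radius between $\sqrt\delta$ and $\sqrt{2\delta}$. By \eqref{eq:lip}, the restriction of $d$ to $E$ is the infimum of $\ell(\beta)$ over connecting curves $(\alpha,\beta)$ in $E$. The associated length space $Z$ is the \emph{thickening} of $X$.

For $e\in Z$ represented by $(x,y)$ we write $\bar e=y$. The \emph{fiber} $C_e\subset X$ is the set of all $x'$ such that $(x',\bar e)$ represents $e$. Since $d$ is continuous, $C_e$ depends upper semicontinuously on $e$.

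\begin{Lemma}\label{lem:Z}
Let $e=(x,y)$ and $e'=(x',y')$ lie in $E$.
\begin{enumerate}
\item If $d(e,e')<\eta$, then $d_{h+\eta}(z,e')=d_{h+\eta}(z,(x,y'))$ for all $z$.
\item If $x,x'$ lie in a connected subset of $\{\lambda(\cdot,y)\le h+\eta\}$, then $d(e,e')\le|y-y'|+\Lambda\eta$.
\item $C_e$ is the component of $x$ in $\{\lambda(\cdot,y)\le h\}$.
\item $Z$ is complete and geodesic.
\end{enumerate}
\end{Lemma}

\begin{proof}
If $d(e,e')<\eta$, then $x,x'$ are joined by a curve in $\{\lambda(\cdot,y')<h+\eta\}$. With \eqref{eq:const} this gives (1). Statement (2) follows from \eqref{eq:const} and \eqref{eq:lip}. The first observation and (2) imply (3).

Completeness follows from compactness of $X$, completeness of $Y$ and continuity of $d$. Let $(x_n,y_n)$ be approximate midpoints of $e,e'$, with errors tending to $0$ and $x_n\to x_\infty$. By uniform continuity of $d$, we may take $x_n=x_\infty$. By Proposition \ref{prop:convex}, $\md d(e,\cdot)+\md d(e',\cdot)$ is uniformly convex on $\{x_\infty\}\times K_{x_\infty}$. So it attains its infimum there, and the minimizer is a midpoint.
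\end{proof}

\section{Geodesics in the thickening}\label{sec:geo}

Fix $z\in Z$ and write $u=d(z,\cdot)$ and $u_\eta=d_{h+\eta}(z,\cdot)$. We will show that $u$ is of type $\kappa$ on $Z$. Geodesics in $Z$ have unit speed.

\subsection{First order behavior}
In this subsection we fix $m=(x_0,y_0)\in Z$ and set $C=C_m$ and $S=\{\lambda(\cdot,y_0)\le h\}$. By Lemma \ref{lem:strand}, $C$ is a Peano continuum, and the other components of $S$ which come close to $C$ have small diameter.

Call $e\in Z$ \emph{$(\theta,T)$-steep} if $d(m,e)\le T$ and $u(e)\le u(m)-(1-\theta)T$.

\begin{Lemma}\label{lem:steep}
For $\theta\in(0,\frac12)$ and all sufficiently small $T>0$ the following holds.
\begin{enumerate}
\item If $d(m,e)\le T$, then $u(e)\ge u(m)-|\bar e-y_0|-\theta T$.
\item Let $e$ be $(\theta,T)$-steep, and let $v:[0,T]\to Y$ be the constant speed geodesic from $y_0$ to $\bar e$. If $0<t\le T$ and $e'$ is $(\theta,t)$-steep, then $|\bar e'-v(t)|\le4\sqrt\theta\,t$.
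\end{enumerate}
\end{Lemma}

\begin{proof}
Let $-\nu$ be the right derivative of $\eta\mapsto u_\eta(m)$ at $0$. The function
\[U(y,\eta)=u_\eta(x_0,y)+\nu\eta-u(m)\]
is convex, with $U(y_0,0)=0$ and $U(y,\eta)\ge-|y-y_0|$. Fix $\eta_1>0$ with $u_{\eta_1}(m)<u(m)-(\nu-\theta)\eta_1$. The same inequality holds for all $e$ near $m$. By convexity, $u_T(e)\le u(e)-(\nu-\theta)T$ for these $e$ and all $T\le\eta_1$. Using Lemma \ref{lem:Z}(1) and continuity in $T$, we get
\[U(\bar e,T)\le u(e)-u(m)+\theta T\]
whenever $d(m,e)\le T$ and $T$ is small. This proves (1).

In (2), we obtain $U(\cdot,t)\le-(1-2\theta)t$ at $\bar e'$ and, by convexity, at $v(t)$. Hence it holds at their midpoint, which therefore has distance at least $(1-2\theta)t$ from $y_0$. Both points are within $t$ of $y_0$, and the claim follows by comparison.
\end{proof}

\begin{Lemma}\label{lem:fork}
For $\eps>0$ there is $\theta\in(0,1)$ such that, for all small $T$, the set
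\[\{p\in Z:\ u(p)\le u(m)-T,\ d(m,p)\le(1+\theta)T\}\]
has diameter at most $\eps T$.
\end{Lemma}

\begin{proof}
The set $W=\{u+d(m,\cdot)<u(m)+2\theta T\}\subset E$ is covered by its open subsets
\[W_1=W\cap\{d(m,\cdot)<(1+2\theta)T\},\qquad W_2=W\cap\{u<u(m)-(1-\theta)T\}.\]
Let $X_1,X_2$ be their projections to $X$. These do not change if we only project points with $\lambda<h$. So they are open, and $X_1\cup X_2$ is acyclic by Lemma \ref{lem:sheets}. Almost shortest curves to $m$ stay in $W_1$, and almost shortest curves to $z$ stay in $W_2$. Thus $X_1$ and $X_2$ are connected, and by (T2) so is $X_1\cap X_2$. Since the sections of $W$ over points of $X$ are convex, $X_1\cap X_2$ is the projection of $W_1\cap W_2$.

The set $W_1\cap W_2$ contains the set in question and consists of $(3\theta,(1+2\theta)T)$-steep points. By Lemma \ref{lem:steep}(2), its image in $Y$ has diameter at most $\eta=4\sqrt{3\theta}(1+2\theta)T$. By Lemma \ref{lem:Z}(2), its diameter in $Z$ is at most $(1+\Lambda)\eta$.
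\end{proof}

Call a point of $Z$ \emph{visible} if it has a representative $(x,y)$ with $x\in C$. Its distance from $m$ is then $|y-y_0|$.

\begin{Lemma}\label{lem:visible}
If $\sigma$ is a geodesic starting at $m$, then $\sigma(t)$ is at distance $o(t)$ from a visible point.
\end{Lemma}

\begin{proof}
Fix $\theta>0$. Apply Lemma \ref{lem:steep}(2) with the endpoint of $\sigma$ in place of $z$. We get a geodesic $v$ from $y_0$, of speed at most $1$, with $|\bar\sigma(t)-v(t)|\le\theta t$ for small $t$. The functions
\[D_t(x)=(\lambda(x,v(t))-\lambda(x,y_0))/t\]
are $2$-Lipschitz by \eqref{eq:quad}. As $t\to0$ they decrease, hence converge uniformly, to a function $D$. For $x\in C_{\sigma(\tau)}$ we have
\begin{equation}\label{eq:slope}
\lambda(x,y_0)+\tau D(x)\le\lambda(x,v(\tau))\le h+\theta\tau.
\end{equation}

The sets $L_t=\bigcup_{\tau\le t}C_{\sigma(\tau)}$ are continua which decrease to $C$. By \eqref{eq:slope}, $D\le\theta$ on $L_t\setminus S$. For small $t$, each component of $L_t\cap S$ other than $C$ has diameter at most $\theta/2$. By boundary bumping it meets the closure of $L_t\setminus S$. So $D\le2\theta$ on $L_t\setminus C$. If also $D_t\le D+\theta$, then \eqref{eq:slope} gives $\lambda(\cdot,v(t))\le h+3\theta t$ on $L_t\setminus C$. Hence $\lambda(\cdot,\bar\sigma(t))\le h+4\theta t$ on the closure of this set.

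If $\sigma(t)$ is not visible, boundary bumping provides a continuum in this closure which joins $C_{\sigma(t)}$ to a point $x\in C$. The ball $K_x$ contains a point $w$ within $2\theta t/\sqrt\delta$ of $\bar\sigma(t)$. By Lemma \ref{lem:Z}(2), $d(\sigma(t),(x,w))\le(2/\sqrt\delta+4\Lambda)\theta t$.
\end{proof}

\begin{Lemma}\label{lem:kink}
If $c$ is a geodesic with $c(0)=m$, defined on a neighborhood of $0$, then
\[u(c(s))+u(c(-s))\ge2u(m)-o(s).\]
\end{Lemma}

\begin{proof}
We may assume $m\ne z$. Fix $\eps>0$, take $\theta$ from Lemma \ref{lem:fork}, and set $T=3s/\theta$. All error terms refer to $s\to0$. Choose visible points $a^\pm$ within $o(s)$ of $c(\pm s)$. On geodesics from $a^\pm$ to $z$ choose $p^\pm$ with $u(p^\pm)=u(m)-T$. Then $d(m,p^\pm)\le T+2s+o(s)$. Lemmas \ref{lem:fork} and \ref{lem:steep}(1) give
\[d(p^+,p^-)\le\eps T,\qquad|\bar p^\pm-y_0|\ge T-o(s).\]
Take a curve $(\alpha,\beta)$ in $E$ through $a^+,p^+,p^-,a^-$, whose three parts realize the distances up to $o(s)$, and such that $\alpha$ starts and ends in $C$. Since $\lambda(\alpha,y_0)\le h+O(s)$, the curve $\alpha$ stays within $o(1)$ of $C$.

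Let $I$ be the open set of times at which $\alpha\notin C$ and $\lambda(\alpha,y_0)<h$. On the closure of a component of $I$, the curve $\alpha$ stays in a component of $S$ other than $C$, so it has diameter $o(1)$ there. For any $\xi\in(0,s)$ we can choose a partition $\tau_0<\dots<\tau_{n+1}$ by points outside $I$, such that each subinterval is either such a closure or is mapped by $\alpha$ to a set of diameter at most $\xi$. Set $x_i=\alpha(\tau_i)$ and
\[B_i=\{y:\ \lambda(x_i,y)\le\max\{h,\lambda(x_i,y_0)\}\}.\]
Let $P$ be the chain of $B_1,\dots,B_n$, and let $\hat a^\pm,\hat p^\pm$ be the marked points on $\hat\beta$. Every $B_i$ contains $y_0$. So the copies of $y_0$ form one point $\hat m\in P$, and distances from $\hat m$ are the same as in $Y$. We claim that
\begin{equation}\label{eq:claim}
|\hat a^+-\hat a^-|\ge2s-o(s).
\end{equation}

Let $w_0\dots w_{n+1}$ be the projection of the geodesic $[\hat a^+,\hat a^-]$. Then $w_i\in B_i$ and $|w_i-y_0|\le2s$. Let $x_i'\in C$ be closest to $x_i$. By uniform local arcwise connectedness of $C$, consecutive points $x_i'$ are joined in $C$ by arcs of diameter $o(1)$. If $x_i\in C$, the neighbors of $x_i'=x_i$ are within $2\xi$ of it. Taking $\xi$ small, we arrange that the adjacent arcs then have diameter at most $s^2$.

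Let $x$ lie on an arc adjacent to $x_i'$. If $x_i\in C$, then $\lambda(x,w_i)\le h+s^2$. Otherwise $\lambda(x_i,y_0)\ge h$, so $\lambda(x_i,w_i)\le\lambda(x_i,y_0)$, and \eqref{eq:quad} gives
\[\lambda(x,w_i)\le\lambda(x,y_0)+4s\,|x-x_i|\le h+o(s).\]
Thus the arcs and the polygon together form an $(h+o(s))$-curve from $a^+$ to $a^-$. Since $d(a^+,a^-)=2s+o(s)$, the claim follows from \eqref{eq:lip}.

Let $\omega^+,\omega^0,\omega^-$ be the Euclidean comparison angles at $\hat m$ of the pairs $(\hat a^+,\hat p^+)$, $(\hat p^+,\hat p^-)$, $(\hat p^-,\hat a^-)$, and let $\omega$ be their sum. We have $|\hat a^\pm-\hat m|=s+o(s)$, and $\omega^0\le2\eps$ for small $s$. If $\omega<\pi$, lay the three comparison triangles side by side. The segment between the outer vertices crosses both inner sides, so $|\hat a^+-\hat a^-|\le2s\sin(\omega/2)+o(s)$. By \eqref{eq:claim}, $\omega\ge\pi-o(1)$. Hence $\cos\omega^++\cos\omega^-\le2\eps+o(1)$. Finally,
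\[u(a^\pm)-u(m)+T=d(a^\pm,p^\pm)\ge|\hat a^\pm-\hat p^\pm|-o(s)\ge T-s\cos\omega^\pm-o(s).\]
Adding the two inequalities proves the lemma, since $\eps$ was arbitrary.
\end{proof}

\subsection{Large fibers}
For the rest of the section we fix a geodesic $c$ in $Z$.

\begin{Lemma}\label{lem:large}
For all but countably many $s$ such that $C_{c(s)}$ is not a point, $u\circ c$ is of type $\kappa$ near $s$.
\end{Lemma}

\begin{proof}
Let $x,x'\in X$ satisfy $f(x)\ne f(x')$. Let $O\ni x$ and $O'\ni x'$ be components of the preimages of the open $r$-balls around $f(x)$ and $f(x')$. Take $r$ so small that their closures are disjoint and Lemma \ref{lem:strand}(1) applies to them. Then over each $y\in Y$ there is at most one point of $Z$ whose fiber meets both closures.

Let $\chi:X\to\R$ equal $\chi_{f(x),r/2}\circ f$ on $O$, equal $\chi_{f(x'),r/2}\circ f$ on $O'$, and vanish elsewhere. For small $\mu>0$, the function $\delta Q\circ f-\mu\chi$ is locally convex. Choose connected open sets $O_1\ni x$ and $O_1'\ni x'$, of diameter at most $\mu/2$, on which $\chi\ge\frac12$.

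Suppose that the fibers of $c(s_0)$ and $c(s_1)$ both meet $O_1$ and $O_1'$, where $s_0<s_1$. We claim that $u\circ c$ is of type $\kappa$ on $[s_0,s_1]$. Let $v:[0,l]\to Y$ be the unit speed geodesic from $\bar c(s_0)$ to $\bar c(s_1)$. For $\eta>0$ and closed intervals $J$ set
\[U_J=\{\min_{t\in J}\lambda(\cdot,v(t))-\mu\chi<h+\eta\}.\]
By Lemma \ref{lem:local}, $U_{[0,l]}$ is acyclic, and by convexity $U_{[0,t]}\cap U_{[t,l]}=U_{\{t\}}$. The set $U_{\{0\}}$ contains $O_1\cup C_{c(s_0)}\cup O_1'$. So $x,x'$ can be joined in $U_{\{0\}}$, and likewise in $U_{\{l\}}$. By (T2) they can be joined in $U_{\{t\}}$. A joining curve has a piece which runs from $\partial O$ to $\partial O'$ outside $O\cup O'$, where $\chi=0$.

Letting $\eta\to0$, we find a point $e_t\in Z$ over $v(t)$ whose fiber meets both closures. It is unique, hence continuous in $t$, and $e_0=c(s_0)$, $e_l=c(s_1)$. By Lemma \ref{lem:Z}(1) and Proposition \ref{prop:convex}, $t\mapsto d_{h+\eta}(z',e_t)$ is of type $\kappa$ for all $z'\in Z$ and $\eta>0$. So is the limit $d(z',e_t)$. In particular, $t\mapsto e_t$ is a geodesic. Taking $z'=c(s_0+t)$ gives $e_t=c(s_0+t)$, and the claim follows.

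Countably many products $O_1\times O_1'$ cover all pairs $(x,x')$ with $f(x)\ne f(x')$, and every fiber which is not a point contains such a pair. For each product, consider the set of $s$ for which $C_{c(s)}$ meets both factors. The claim covers all its elements except its minimum and maximum.
\end{proof}

\subsection{Small fibers}
Choose a $C^2$ function $H_0$ with $H_0''=1-\kappa\md(u\circ c)$, and set $\Theta=\md(u\circ c)-H_0$. Our goal is to show that $\Theta$ is convex.

\begin{Lemma}\label{lem:var}
Let $a\ge0$, $q\in Y$ and $V_\eta(x,y)=a\md u_\eta(x,y)+|q-y|^2$. Let $I$ be a compact interval, and let $O\subset X$ and $B\subset Y$ be open sets with $C_{c(s)}\subset O$ and $\bar c(s)\in B$ for $s\in I$. Assume, for all small $\eta>0$ and all $(x,y)\in O\times B$ with $\lambda(x,y)=h$, that $V_\eta(x,\cdot)$ takes a value less than $V_\eta(x,y)$ on the segment $[y,f(x)]$. Then $a\Theta+|q-\bar c|^2$ is convex on $I$.
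\end{Lemma}

\begin{proof}
Subdividing $c|_I$ finely, we find a curve $(\alpha,\beta):I\to E$ with the same ends, $\eta$-close to $c$ in $Z$, and with $\ell(\beta|_J)\le|J|+\eta$ for all subintervals $J$. For small $\eta$, the curve $\alpha$ lies in $O$. Choose a partition $(\tau_i)$ which cuts $\alpha$ into pieces of diameter less than $\eta$. Set $x_i=\alpha(\tau_i)$, and let $P$ be the chain of the balls $K_{x_i}$. By \eqref{eq:const}, the functions $u_\eta(x_i,\cdot)$ on $Y_i$ define a $1$-Lipschitz function $\hat u$ on $P$, and $\hat u\circ\hat\beta=u_\eta(\alpha,\beta)$. In the same way $V_\eta$ defines a function $\hat V$.

Let $\gamma$ be the geodesic between the ends of $\hat\beta$, and $w_0\dots w_{n+1}$ its projection. Together with $\alpha$, this polygon forms an $(h+\eta)$-curve. So $\ell(\gamma)\ge|I|-\Lambda\eta$. As $P$ is $\CAT(0)$, the uniform distance between $\hat\beta$ and $\gamma$, parametrized on $I$ with constant speed, tends to $0$ with $\eta$. In particular the polygon lies in $B$, and it suffices to prove
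\[(\hat V\circ\gamma)''\ge a\,(1-\kappa\md(\hat u\circ\gamma))\]
in the arclength parameter. On the edges this holds by Proposition \ref{prop:convex}. We have to show that the derivative does not jump down at a corner $w=w_i=\dots=w_j$, where $w_{i-1}\ne w\ne w_{j+1}$.

The convex functions $V_\eta(x_k,\cdot)$, $i-1\le k\le j$, agree near $w$; let $V$ be one of them. Let $w^t$ minimize $V+|w-\cdot|^2/2t$ on $Y$. Then $w^t\to w$ as $t\to0$, and uniform convexity gives the standard resolvent inequality
\begin{equation}\label{eq:prox}
2t\,(V(y)-V(w^t))\ge|y-w^t|^2-|y-w|^2\qquad\text{for all }y\in Y.
\end{equation}
We claim that $w^t\in K_{x_k}$ for $i\le k\le j$ and small $t$. This is clear if $\lambda(x_k,w)<h$. Otherwise, our assumption and convexity give a point $y\in[w,f(x_k)]$ near $w$ with $V(y)<V(w)$. By \eqref{eq:prox}, $|y-w^t|\le|y-w|$ for small $t$. Hence $|f(x_k)-w^t|\le|f(x_k)-w|$, as claimed.

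Let $y^\pm$ lie on the two edges at $w$, at the same small distance $r$ from $w$. Since the polygon is shortest, $|y^+-w^t|+|y^--w^t|\ge2r$. Adding \eqref{eq:prox} for $y^+$ and $y^-$, we get $V(y^+)+V(y^-)\ge2V(w^t)$. Now let $t\to0$.
\end{proof}

\begin{Proposition}\label{prop:Z}
The thickening $Z$ is $\CAT(\kappa)$.
\end{Proposition}

\begin{proof}
We use the following criterion. Let $g$ be a Lipschitz function on an open interval, with $g(s+t)+g(s-t)\ge2g(s)-o(t)$ at every $s$. If $g$ is convex near all but countably many points, then it is convex. Indeed, the exceptional set is closed and countable, and the inequality excludes isolated points. By Lemma \ref{lem:kink}, $\Theta$ satisfies this inequality. In view of Lemma \ref{lem:large}, it suffices to show that $\Theta$ is convex near each $s_0$ for which $C_{c(s_0)}$ is a single point $x_0$.

Set $q=f(x_0)$, and let $O$ be the open $\sqrt\delta/2$-ball around $x_0$. Choose an open interval $I\ni s_0$ on which all fibers lie in $O$. If $x\in O$ and $\lambda(x,y)=h$, then
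\begin{equation}\label{eq:in}
|q-f(x)|<\sqrt\delta/2<|q-y|.
\end{equation}
By Lemma \ref{lem:var} with $a=0$, the function $\rho=|q-\bar c|^2$ is convex on $I$. We will show that $a\Theta+\rho$ is convex on $I$ for every $a>0$; letting $a\to\infty$ then finishes the proof. By the criterion and Lemma \ref{lem:large}, we only need convexity near those $s\in I$ for which $m=c(s)=(x,y)$ has fiber $\{x\}$. Here $\lambda(x,y)=h$, since otherwise the fiber would contain a neighborhood of $x$.

We claim that the derivative of $\md u(x,\cdot)$ at $y$ in the direction of $f(x)$ is non-positive. This is clear if $m=z$. Otherwise, apply Lemma \ref{lem:visible} to a geodesic from $m$ to $z$. We get points $w_t\in K_x$ with $|w_t-y|=t+o(t)$ and $u(x,w_t)=u(m)-t+o(t)$. Since $|f(x)-w_t|\le|f(x)-y|$, the Euclidean comparison angle at $y$ between $w_t$ and $f(x)$ is at most $\pi/2$. Fix $\theta>0$, and let $y_t\in[y,f(x)]$ have distance $\theta t$ from $y$. Then $|y_t-w_t|\le t\sqrt{1+\theta^2}+o(t)$, so
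\[u(x,y_t)\le u(m)+\theta^2t/2+o(t).\]
Thus the derivative of $u(x,\cdot)$ is at most $\theta/2$, and the claim follows.

By the claim and \eqref{eq:in}, $V_0(x,\cdot)$ takes a value less than $V_0(x,y)$ on $[y,f(x)]$. By continuity, this remains true for $V_\eta$ and all pairs near $(x,y)$, if $\eta$ is small. Lemma \ref{lem:var} shows that $a\Theta+\rho$ is convex near $s$.
\end{proof}

\section{Main result}

\begin{proof}[Proof of Theorem \ref{thm:gen}]
We assume $X=|X|_f$ and denote the distance of $\intr X_f$ by $d_X$.

Let first $\kappa\le0$. Consider the thickenings $Z_n$ for a sequence $\delta_n\to0$. The maps $\iota_n(x)=(x,f(x))$ from $(X,d_X)$ to $Z_n$ are $1$-Lipschitz. Conversely, let $e_n=(x_n,y_n)$ and $e_n'=(x_n',y_n')$ be points of $Z_n$, with $x_n\to x$ and $x_n'\to x'$ in $X$. Then
\begin{equation}\label{eq:lsc}
d_X(x,x')\le\liminf d(e_n,e_n').
\end{equation}
Indeed, since $f$ preserves diameters of connected sets, a curve $(\alpha,\beta)$ in the $n$-th set $E$ satisfies
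\[|\alpha(\tau)-\alpha(\tau')|\le\ell(\beta|_{[\tau,\tau']})+2\sqrt{2\delta_n}.\]
Take almost shortest curves, and for $t\in[0,1]$ evaluate $\alpha$ at a time when $\beta$ has covered the fraction $t$ of its length. As $X$ is compact, the Arzel\`a--Ascoli argument yields a limit curve from $x$ to $x'$ whose length is at most the right side of \eqref{eq:lsc}. In particular, $d(\iota_nx,\iota_nx')\to d_X(x,x')$.

Let $d_X(p,p')<\infty$. Let $(x_n,y_n)$ be the midpoint of $\iota_np$ and $\iota_np'$, and let $m$ be a limit point of $(x_n)$. By Proposition \ref{prop:Z} and \eqref{eq:lsc}, for every $z$ at finite distance from $p$, the distance $d_X(z,m)$ is at most the corresponding median of the comparison triangle of $z,p,p'$. Taking $z=p,p'$ shows that $m$ is a midpoint, and taking for $z$ any midpoint shows that it is the only one. So the median comparison holds in all triangles, and $\intr X_f$ is $\CAT(\kappa)$.

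Now let $\kappa>0$, and rescale to $\kappa=1$. By Berestovskii's theorem \cite[II.3.14]{BH}, a space is $\CAT(1)$ if and only if its Euclidean cone is $\CAT(0)$. Map the Peano continuum $\hat X=(X\times[0,1])/(X\times\{0\})$ to the cone over $Y$ by $\hat f(x,t)=t\cdot f(x)$. Let $A$ be a non-empty closed convex subset of the unit ball of this cone.

If $A$ contains the tip, then $\hat f^{-1}(A)$ is contractible. Otherwise, let $a\in A$ be closest to the tip, at distance $r>0$. By comparison, the angle between $a$ and any point of $A$ has cosine at least $r$. So the radial projection $K\subset Y$ of $A$ is a small convex set. The map $\hat f^{-1}(A)\to f^{-1}(K)$ is a surjection of compact spaces whose fibers are intervals. By the Vietoris--Begle theorem, $\hat f^{-1}(A)$ is acyclic.

By the case $\kappa=0$, the space $\intr{\hat X}_{\hat f}$ is $\CAT(0)$. It equals $\langle\hat X\rangle_{\hat f}$, since $\hat f$ has totally disconnected fibers. Away from the tip, the image of a curve $(\alpha,t)$ has the length of the plane curve with radius $t$ and with the arclength of $f\circ\alpha$ as angle. Hence $\langle\hat X\rangle_{\hat f}$ is the unit ball in the Euclidean cone over $(X,\min\{d_X,\pi\})$. By scaling, the whole cone is $\CAT(0)$. Thus $\intr X_f$ is $\CAT(1)$.
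\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For a small convex set $K$, the saddle condition implies that $\R^2\setminus f^{-1}(K)$ is connected. By Alexander duality $f^{-1}(K)$ is acyclic, and Theorem \ref{thm:gen} applies.

Points are small convex sets, so $f$ has no bubbles in the sense of \cite{PS}. By \cite[Lemma 3.3]{PS}, a form of Moore's theorem, $|\D|_f$ is a disc retract: the mapping cylinder of the boundary curve $\mathbb S^1\to|\D|_f$ is a disc. In particular, this curve is not contractible in any proper closed subset of $|\D|_f$. If its length is less than $2R_\kappa$, Reshetnyak's majorization theorem contracts it within a compact subset of $\intr\D_f$ of finite diameter. This subset must be the whole space. So the continuous bijection $\intr\D_f\to|\D|_f$ is a homeomorphism.
\end{proof}

\section{Length-minimizing, harmonic and ruled discs}

By \cite[Theorem 1.1]{LP}, for every non-empty small convex set $K$ there is a $1$-Lipschitz retraction $\Psi:Y\to K$ whose local Lipschitz constant is less than $1$ at each point outside $K$. We use it as in \cite[Lemma 4.4]{LW}.

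\begin{proof}[Proof of Corollary \ref{cor:min}]
Suppose that a component $U$ of $\D\setminus f^{-1}(K)$ misses the boundary. Then $f(\partial U)\subset K$, so $f$ is not constant on $U$. Let $g$ equal $\Psi\circ f$ on $U$ and $f$ elsewhere. It is continuous, and $\ell(g\circ\gamma)\le\ell(f\circ\gamma)$ for all curves $\gamma$.

Let $f$ be length-minimizing. No curve in $U$ has an image of finite positive length, since $g$ would shorten it. Hence any curve which meets $U$ and has a rectifiable image stays in $U$, and $f$ is constant on it. Choose $x\in U$ at which $f$ is not locally constant. Using radial contraction, choose a continuous map $\Phi:Y\to Y$ which fixes $K$ and is constant near $f(x)$. Replacing $f$ by $\Phi\circ f$ on $U$ increases no length. It also collapses a non-constant image curve near $f(x)$. This contradicts minimality.

Let $f$ be harmonic, that is, energy minimizing for its boundary values \cite{KS}. As explained in \cite[Section 8.1]{LW}, $g$ is a Sobolev map whose approximate metric differential is at most that of $f$. On $U$ it is strictly smaller almost everywhere the latter is non-zero. So $f$ has zero energy on $U$ and is constant there, a contradiction.

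Let $f$ be ruled. The vertical segment through a point $x\in U$ meets $\partial U$ on both sides of $x$. By convexity, $f(x)\in K$, again a contradiction.
\end{proof}

\section{An example}

We blow up the points of a Cantor set of positive area to segments, in such a way that diagonal curves through this set cannot be lifted to the parameter disc.

\begin{proof}[Proof of Theorem \ref{thm:ex}]
\emph{Construction.} Let $\Sigma=[0,5]^2$, and let $s_1,\dots,s_4$ be the homotheties of ratio $\frac15$ from $\Sigma$ onto the squares $[i,i+1]\times[j,j+1]$ with $i,j\in\{1,3\}$. The images of $\Sigma$ under $n$-fold compositions are the \emph{squares of level $n$}. They define a Cantor set $F=F_1\times F_1$. The \emph{door} of a square is its lower side, and its \emph{wall} is the union of the other three sides.

Set $A=[2,3]\times\{0\}$. Choose a polygonal arc $J_1$ which has the same ends as $A$ and otherwise lies in the interior of $\Sigma$. We require that $J_1\cap s_i(\Sigma)=s_i(A)$, and that $J_1\cup A$ encloses the rest of $s_i(\Sigma)$. To obtain it, take an arc around all four squares and push four thin disjoint fingers from it to the segments $s_i(A)$. Replace each $s_i(A)$ by $s_i(J_1)$ and iterate. The limit is an arc $J\supset F$ with $J\cap s_i(\Sigma)=s_i(J)$.

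Let $\Omega^+\ni b^+=(0,0)$ and $\Omega^-\ni b^-=(\frac52,0)$ be the two components of $\Sigma\setminus J$. Then $s_i(\Omega^\pm)\subset\Omega^\mp$. So the walls of even level lie in $\Omega^+$, and those of odd level in $\Omega^-$. Join $b^\pm$ to each $s_i(b^\mp)$ by an axis-parallel polygon in $\Omega^\pm$. Let $W$ be the union of $F$, all walls, and these eight polygons with their images under all compositions of the $s_i$. Then $W$ is compact and $W\cap J=F$.

By the Schoenflies theorem, there is a homeomorphism $\Phi:[0,1]\times[-1,1]\to\Sigma$ which sends $[0,1]\times\{0\}$ to $J$ and the upper half to $\Omega^+$. Let $\eps(a)\le\frac12$ be half the distance from $(a,0)$ to $\Phi^{-1}(W)$. Let $\pi_a$ be the odd function on $[-2,2]$ which is affine on $[0,1]$ and on $[1,2]$, with $\pi_a(1)=\eps(a)$ and $\pi_a(2)=1$. Identify $\D$ with $[0,1]\times[-2,2]$, and set $\pi(a,b)=\Phi(a,\pi_a(b))$.

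The fibers of $\pi$ over $F$ are segments, and $\pi$ maps their dense complement homeomorphically onto $\Sigma\setminus F$. Moreover, $\pi$ embeds each of the rectangles $D^\pm=\{\pm b\ge1\}$, and $\pi(D^\pm)$ contains $F\cup(W\cap\Omega^\pm)$.

Let $\zeta:[0,5]\to[0,1]$ be the Cantor function of $F_1$, and let $\varphi(t)=\frac9{10}\zeta(t)+\frac t{50}$. Define
\[f=(\varphi\times\varphi)\circ\pi:\D\to[0,1]^2.\]
From now on we measure lengths in $\Sigma$ after applying the homeomorphism $\varphi\times\varphi$. Then squares of level $n$ have sides of length at most $2^{-n}$.

\emph{The map $f$ is length-minimizing.} Each point of $\Sigma\setminus F$ lies on a horizontal or vertical segment which crosses $\Sigma$ and misses $F$. Its lift joins two boundary points of $\D$, and $f$ maps it to a geodesic. A competitor which increases no length must agree with $f$ on this lift. By density, it equals $f$.

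\emph{The map $f$ is length-continuous.} Outside $\pi^{-1}(F)$ it is a local homeomorphism. So it suffices to show that the preimage of a square $\Sigma'$ of level $n$ has diameter $O(2^{-n})$ in $\langle\D\rangle_f$. The boundary of $\Sigma'$ misses $F$, and each point of $\Sigma'\setminus F$ is joined to it by an axis-parallel segment missing $F$. These curves lift. Each point of $F\cap\Sigma'$ is reached from $\partial\Sigma'$ by an infinite concatenation of our polygons inside $W\cap\Omega^+$, of total length $O(2^{-n})$. This curve lifts to $D^+$. Moving inside a fiber costs no length.

\emph{There is no curvature bound.} Consider $g(t_1,t_2)=\frac9{10}(\zeta(t_1)\pm\zeta(t_2))$, with either sign. It is locally $1$-Lipschitz on $\Sigma\setminus F$, because there one of the summands is locally constant. We claim that, for every curve $\gamma$ in $\D$, the values of $g$ at the ends of $\pi\circ\gamma$ differ by at most $\ell(f\circ\gamma)$.

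After subdividing, we may assume that $\gamma$ misses $D^+$ or $D^-$. Then $\pi\circ\gamma$ misses all walls of level $n$, for arbitrarily large $n$. If it starts in a square of level $n$, discard the part before its last visit to this square, and treat the other end likewise. This changes the end values of $g$ by $O(2^{-n})$. For each square of level $n$ in turn, the first and last visits now lie on its door, and we replace the part between them by a segment in the door. The resulting curve is not longer and misses $F$. Letting $n\to\infty$ proves the claim.

Hence the corners of a square of level $n$ form a quadrilateral in $\langle\D\rangle_f$ with sides at most $2^{-n}$ and both diagonals at least $1.8\cdot2^{-n}$. In a $\CAT(\kappa)$ space, a quadrilateral with sides at most $l$ has a diagonal of length at most $(\sqrt2+o(1))\,l$ as $l\to0$. So $\langle\D\rangle_f$ is not $\CAT(\kappa)$.
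\end{proof}

In this example $\intr\D_f$ is the flat unit square, in accordance with Corollary \ref{cor:min}.

\section{Questions}

Our curvature bounds concern $\langle\D\rangle_f$ only when it agrees with the intrinsic space.

\begin{Question}
Do $\langle\D\rangle_f$ and $\intr\D_f$ agree for every Lipschitz saddle map $f$?
\end{Question}

\begin{Question}
Does Theorem \ref{thm:gen} hold for compact metric spaces $X$ which are not locally connected?
\end{Question}

\end{document}
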